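\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{ithm}{Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\RS}{\textup{\textbf{RS}}}
\newcommand{\MW}{\textup{\textbf{MW}}}
\newcommand{\LTC}{\textup{\textbf{LTC}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
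\DeclareMathOperator{\Ver}{Ver}

\begin{document}
\title[Stark units and non-abelian extensions]{Stark units and non-abelian extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stark conjectures, Gras conjecture, equivariant Tamagawa numbers.}

\begin{abstract}
We prove that Rubin's integral Stark conjecture, which concerns abelian extensions only, implies the $p$-part of the leading term conjecture at $s=0$ for every Galois extension of totally real fields and every odd prime $p$. This extends the Gras-type formula of B\"uy\"ukboduk to non-abelian Galois groups, with arbitrary ramification and without Leopoldt's conjecture.
\end{abstract}

\maketitle

\section*{Introduction}
K. B\"uy\"ukboduk proves in~\cite{buy} that the Stark elements predicted by Rubin~\cite{ru96} compute class numbers. His formula is
\begin{equation*}
|A_L^\chi|=[\wedge^r(O_L^\times)^\chi:\ZZ_p\varepsilon_L^\chi].\tag{$*$}
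\end{equation*}
Here $\chi\ne1$ is an even character, of order prime to $p$ and unramified above $p$, of a totally real field of degree $r$. The field $L$ is cut out by $\chi$ and is assumed to satisfy Leopoldt's conjecture.

Burns, Sakamoto and Sano~\cite{bss} removed Leopoldt's conjecture and, under local hypotheses, allowed $p$ to divide the degree. For $p>3$, Bullach and Burns~\cite{bb} derive from Rubin's conjecture cases of the \emph{leading term conjecture}. This is the equivariant Tamagawa number conjecture at $s=0$, and it is the general form of $(*)$.

All these results concern abelian extensions. For a non-abelian extension the leading term conjecture also asserts congruences between leading terms over different base fields. Such congruences are known for $p$-adic $L$-functions~\cite{rw,rwjams,kakde}. Their application to the transcendental leading terms of even characters has required the $p$-adic Stark conjecture and Leopoldt's conjecture (\emph{cf.}~\cite{jn}). We show that Rubin's abelian conjecture is enough.

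Fix a totally real field $k$ of degree $r$ and a prime $p\neq2$. For a finite Galois extension $L/k$, write $\LTC_p(L/k)$ for the $p$-part of the leading term conjecture (see \S\ref{sec:defect}). Our only hypothesis is:
\begin{itemize}
\item[\RS] Conjecture $\mathrm B'$ of~\cite{ru96} holds, after tensoring with $\ZZ_{(p)}$, for all abelian extensions of all number fields containing $k$.
\end{itemize}
Note that this includes more instances of Rubin's conjecture than are used in~\cite{buy}, since the base field and the set of split places vary.

\begin{ithm}[\textbf{A}]
Assume \RS. Then $\LTC_p(L/k)$ holds for every finite Galois extension $L/k$ with $L$ totally real or CM.
\end{ithm}

The proof has four steps. In Section~\ref{sec:det} we show that on a \emph{free} pro-$p$ group the non-abelian congruences follow from integrality on the abelian subquotients. In Section~\ref{sec:abelian} we deduce this integrality from \RS. In Section~\ref{sec:odd} we treat totally odd characters, for which the congruences of Ritter and Weiss are available. The main step is Section~\ref{sec:even}. There we write the difference between an even character and a suitable odd one in terms of characters induced from fields over which the free case applies.

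In the last section we make Theorem (\textbf{A}) explicit in the setting of $(*)$. Let $\chi\neq1$ be a totally even character of $G_k$ of order prime to $p$, let $k_\chi$ be the field it cuts out, and put $\OO=\ZZ_p[\chi]$. Let $M/k$ be a Galois $p$-extension with group $P$, and let $L=Mk_\chi$. Let $S$ be a finite set containing the infinite places and the primes ramified in $L$. As in~\cite{buy}, suppose that no finite prime of $S$ splits completely in $k_\chi$. After identifying $\CC$ with $\CC_p$, the Dirichlet regulator is an isomorphism $\lambda:\CC_p\otimes_\OO(O_L^\times)^\chi\to\CC_p[P]^r$.

\begin{ithm}[\textbf{B}]
Assume \RS. There is an exact sequence
$$0\lra(O_L^\times)^\chi\lra\OO[P]^{n+r}\stackrel{B}{\lra}\OO[P]^n\lra A_L^\chi\lra0$$
such that, for every $\OO[P]$-linear $\Phi:\OO[P]^{n+r}\to\OO[P]^r$ and every representation $\rho$ of $P$,
$$L_S^*(0,\chi^{-1}\check\rho)\cdot\det\rho(\Phi\circ\lambda^{-1})=\det\rho(B,\Phi).$$
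\end{ithm}

For $P=1$ this is $(*)$. For abelian $P$ it says that the values $\Phi(\varepsilon_L^\chi)$ generate the Fitting ideal of $A_L^\chi$.

We do not treat $p=2$, and we do not prove Theorem (\textbf{A}) for fields $L$ of arbitrary signature. Proposition~\ref{sharp} shows that the latter cannot be deduced from the abelian case and Theorem (\textbf{A}) by Artin formalism alone.

Several ideas are borrowed. The congruences of \S\ref{sec:mw} are a form of the M\"obius--Wall congruences of~\cite{rwjams}, and Proposition~\ref{criterion} is a variant of the criteria in~\cite{rwjams,kakde}. Killing the class group by split primes, as in Lemma~\ref{euler}, goes back to~\cite{ru96}. Auxiliary ramified extensions are used to study the abelian conjecture in~\cite{bbds,dks}. The primes in Lemma~\ref{aux} are chosen like the core vertices of~\cite{mr}.

\section{Determinants of units of $p$-adic group rings}
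\label{sec:det}
Let $\OO$ be a finite unramified extension of $\ZZ_p$, with Frobenius $\sigma$ and residue field $\FF$. For a profinite group $\Pi$, let $R(\Pi)$ be the group of virtual $\CC_p$-valued characters with open kernel. For a square matrix $A$ over $\OO[[\Pi]]$ put $\Det(A)(\rho)=\det\rho(A)$.

Given $f\in\Hom(R(\Pi),\CC_p^\times)$ and an open subgroup $U$, define a distribution $f_U$ on $U^\ab$ by $\psi(f_U)=f(\Ind_U^\Pi\psi)$ for all linear characters $\psi$ of $U$. For $\Pi$ pro-$p$, put
$$\cA(\Pi)=\{f: f_U\in\OO[[U^\ab]]^\times\text{ for all }U\},\qquad \cD(\Pi)=\Det(\OO[[\Pi]]^\times).$$
Then $\cD(\Pi)\subset\cA(\Pi)$. The $f_U$ determine $f$, as $p$-groups are monomial. By compactness, membership of $\cD(\Pi)$ can be tested on finite quotients.

For a finite $p$-group $P$, the group $\cA(P)$ is compact and
\begin{equation}\label{pgroup}
\cA(P)/\cD(P)\text{ is a finite $p$-group.}
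\end{equation}
Indeed, $\cA(P)$ is closed and $\cD(P)$ is open in the unit group of the maximal order of the centre of $\OO[1/p][P]$. Moreover $f(\Ind_U^P\psi)\equiv f(1)^{[P:U]}$ modulo the maximal ideal, by induction on the index. So $f/\Det(f(1))$ takes its values in the principal units.

\subsection{The logarithm}
Let $\Pi$ be pro-$p$ and $f\in\cA(\Pi)$. A \emph{class function} will mean a locally constant $\ZZ_p$-valued class function. It is \emph{abelian} if it factors through the abelianization. Put $F^{(p)}(x)=F(x^p)$.

Extend $\rho\mapsto\log f(\rho)$ to a $\CC_p$-linear form $\ell$. For $\varphi$ abelian on $U$ we have $\ell(\Ind_U^\Pi\varphi)=\varphi(\log f_U)$, so $\ell$ maps class functions to $\OO[1/p]$. Put
$$t(F)=\ell(F)-p^{-1}\sigma\ell(F^{(p)}).$$
For $f=\Det(u)$ this is the integral logarithm of $u$. We use the theorem of Oliver and Taylor (Theorem 6.6 of~\cite{oliver}): for a finite $p$-group $P$, the integral logarithms of units of $\OO[P]$ are exactly the $\OO$-linear combinations $\sum a_g[g]$ of conjugacy classes with $\prod g^{\mathrm{Tr}\,a_g}=1$ in $P^\ab$. Applied to $f_U$, it gives
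\begin{equation}\label{ablog}
\ell(\Ind_U^\Pi\varphi)-p^{-1}\sigma\ell(\Ind_U^\Pi(\varphi^{(p)}))\in\OO\qquad(\varphi\text{ abelian}).
\end{equation}

\begin{lemma}\label{torsion}
Suppose $t(F)\in\OO$ for all class functions $F$. After dividing $f$ by an element of $\cD(\Pi)$, every $f_U$ is a group element $x_U\in U^\ab$, and $x_\Pi=1$.
\end{lemma}
\begin{proof}
On a finite quotient $P$, the image of $t$ in $\OO[P^\ab]$ is the integral logarithm of $f_P$. Hence $t$ is the integral logarithm of a unit of $\OO[P]$. By compactness we may assume $t=0$.

Then $\ell(1)=0$. Since $x\mapsto F(x^{p^n})$ is constant for large $n$, we get $\ell=0$. So the values of $f$ are roots of unity, and $f_U=\zeta_Ux_U$ with $\zeta_U$ a root of unity in $\OO$ (Theorem 7.3 of~\cite{oliver}). Divide by $\Det(\zeta_\Pi x_\Pi)$. If $[W:V]=p$ then $\zeta_V=f(\Ind_V^\Pi1)=\zeta_W^p$, so all $\zeta_U$ are now $1$.
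\end{proof}

\subsection{Free pro-$p$ groups}
In this subsection $\Pi$ is free pro-$p$ of finite rank. So are its open subgroups.

\begin{lemma}\label{additive}
Every class function on $\Pi$ is a finite sum of functions $\Ind_U^\Pi\varphi$ with $\varphi$ abelian.
\end{lemma}
\begin{proof}
By Mackey's formula these sums form a $\ZZ_p$-algebra. A class function $F$ has finitely many values, so the indicator function of $\{F\equiv a\bmod p\}$ is a polynomial in $F$ over $\ZZ_p$. It therefore suffices to show that the algebra separates conjugacy classes modulo $p$.

Let $g\ne1$ and $g'$ be non-conjugate. The centralizer of $g$ is free with non-trivial centre, so it has a generator $h$ with $g=h^{p^m}$. Choose an open normal subgroup $N_0$ not containing $h$, and put $U_0=\langle h\rangle N_0$. Then $h$ is part of a basis of $U_0$. By compactness there is an open normal $N\subset N_0$ such that $g$ and $g'$ are not conjugate modulo $N$, and every element commuting with $g$ modulo $N$ lies in $U_0$. Put $U=\langle h\rangle N$.

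Let $\delta:U_0\to\ZZ_p[U_0/U]$ be the crossed homomorphism sending $h$ to the trivial coset $e$ and the rest of the basis to $0$. The coefficient of $e$ in $\delta(u)$ defines a homomorphism $\vartheta:U\to\ZZ_p$. If $x\in U_0$ and $y=x^{-1}gx\in U$, then
$$\delta(y)=p^mx^{-1}e+(y-1)x^{-1}\delta(x).$$
Hence $\vartheta(y)$ is $p^m$ if $x\in U$, and $0$ otherwise. Let $\varphi$ be the indicator function of $\{u\in gN:\vartheta(u)\equiv p^m\bmod p^{m+1}\}$. It is abelian on $U$, and $\Ind_U^\Pi\varphi$ is $1$ at $g$ and $0$ at $g'$.
\end{proof}

\begin{prop}\label{free}
$\cA(\Pi)=\cD(\Pi)$.
\end{prop}
\begin{proof}
Let $f\in\cA(\Pi)$, and let $V\subset W$ be open subgroups with $[W:V]=p$. We claim that
\begin{equation}\label{offV}
\ell(\Ind_W^\Pi F)\in\OO\quad\text{if $F$ is a class function on $W$ vanishing on $V$.}
\end{equation}
Write $F=\sum\Ind_{U_i}^W\varphi_i$ by Lemma~\ref{additive}. Multiplying by the indicator function of $W-V$, we may assume that $\varphi_i$ vanishes on $U_i\cap V$. Then $\varphi_i^{(p)}=0$, and (\ref{ablog}) proves the claim.

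For a class function $F$ on $V$, the function $(\Ind_V^WF)^{(p)}-\Ind_V^W(F^{(p)})$ vanishes on $V$ and equals $pF(y^p)$ at $y\notin V$. Apply this along a chain of subgroups of successive index $p$ from $U$ to $\Pi$. With (\ref{offV}) and (\ref{ablog}) we obtain $t(\Ind_U^\Pi\varphi)\in\OO$ for all abelian $\varphi$. By Lemmas~\ref{additive} and~\ref{torsion}, we may assume $f_U=x_U$ and $x_\Pi=1$.

Suppose $x_W=1$. The element $x_V$ is $W$-invariant, and $W$ has strict cohomological dimension at most $2$. Hence $x_V=\Ver(y)$ for some $y\in W^\ab$ (see 3.6.4 of~\cite{nsw}). For a linear character $\psi$ of $W$,
$$\psi(y)^p=\psi(x_V)=\prod_{\xi\in\widehat{W/V}}\psi\xi(x_W)=1.$$
As $W^\ab$ is torsion-free, $x_V=1$. By induction $f=1$.
\end{proof}

\begin{cor}\label{cover}
For every finite $p$-group $P$ there is a surjection of finite $p$-groups $\tilde P\to P$ such that $\cA(\tilde P)\to\cA(P)$ has image in $\cD(P)$.
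\end{cor}
\begin{proof}
Write $P$ as a quotient of a free $\Pi$, and let $\tilde P$ run through the intermediate finite quotients. The elements of $\cA(\tilde P)$ with image outside $\cD(P)$ form an inverse system of compact sets. Its limit is empty by Proposition~\ref{free}, so one of the sets is empty.
\end{proof}

\subsection{M\"obius--Wall congruences}
\label{sec:mw}
Let $P$ be a finite $p$-group. Let $H=H_1\times H_0$, with $H_1\cong\ZZ_p^d$ and $H_0$ a finite abelian $p$-group. Put $R=\OO[[H]]$, and let $R'$ be obtained from $R$ by inverting $\OO[[H_1]]-p\OO[[H_1]]$. Extend $\sigma$ to $R'$ by $h\mapsto h^p$ for $h\in H$. For $U\le P$, an element of $R[U^\ab]$ is a unit in the local ring $R'[U^\ab]$ exactly when its image in $\FF[[H_1]]$ is non-zero.

A \emph{tuple} is a family $b=(b_U)_{U\le P}$ with $b_U\in R'[U^\ab]$. For $V\le U$ of index $p^i$, define a ring homomorphism
$$v_{U,V}:R'[U^\ab]\lra R'[V^\ab],\qquad ax\longmapsto\sigma^i(a)\Ver(x).$$
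Let $V\trianglelefteq W\le P$. A finite $W/V$-set $Y$ with an equivariant map $\deg:Y\to V^\ab$ has a \emph{mark vector} $(\sum_{y\in Y^U}\deg y)_{V\le U\le W}$. The mark vectors span a subring $\BB_{W,V}$ of $\prod_U\ZZ[V^\ab]$.

\begin{define}
A tuple $b$ \emph{satisfies} \MW\ if $(v_{U,V}b_U)_{V\le U\le W}$ lies in $R'\otimes\BB_{W,V}$ for all $V\trianglelefteq W\le P$.
\end{define}

Write $\mu$ for the M\"obius function of finite groups. On $p$-groups it vanishes unless the group is elementary abelian, and $\mu(\ZZ/p)=-1$.

\begin{lemma}\label{ring}
\begin{itemize}
\item[(i)] The tuples satisfying \MW\ form a ring. If $b$ satisfies \MW\ and all $b_U$ are units, then $b^{-1}$ satisfies \MW.
\item[(ii)] If $b$ satisfies \MW\ and has coefficients in $R$, then $(v_{U,V}b_U)_U$ lies in $R\otimes\BB_{W,V}$.
\item[(iii)] A conjugation-equivariant tuple $b$ satisfies \MW\ if, for all $V\trianglelefteq W$,
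\begin{equation}\label{mobius}
\sum_{V\le U\le W}\mu(U/V)\,v_{U,V}b_U\in\mathrm{tr}_{W/V}R'[V^\ab].
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(i) holds because $\prod_UR'[V^\ab]$ is integral over $R'\otimes\BB_{W,V}$. (ii) holds because $R\otimes Z\to R'\otimes Z$ is injective for every finitely generated abelian group $Z$.

For (iii), fix $m\in V^\ab$ with stabilizer $W_m$, and let $\beta_U$ be the coefficient of $m$ in $v_{U,V}b_U$. It vanishes unless $U\le W_m$. Sets lying over the orbit of $m$ correspond to $W_m/V$-sets. So we must show that $(\beta_U)$ lies in the Burnside ring of $W_m/V$ over $R'$. This ring is cut out by conjugation invariance and the congruences
$$\sum_{U\le U'\le N}\mu(U'/U)\beta_{U'}\equiv0\bmod[N:U],\qquad N=N_{W_m}(U).$$
To obtain these, apply $v_{U,V}$ to (\ref{mobius}) for the pair $U\trianglelefteq N$, and take the coefficient of $m$.
\end{proof}

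A square matrix $A$ over $R[P]$ gives a tuple $\Det(A)$, defined by $\psi(\Det(A)_U)=\det(\Ind_U^P\psi)(A)$.

\begin{lemma}\label{wall}
$\Det(A)$ satisfies \MW.
\end{lemma}
\begin{proof}
Suppose first that $A=1-ag$, with $g\in P$ and $\sigma(a)=a^p$. For $x\in\langle g\rangle\backslash P/U$ put $w_U(x)=a^m\cdot x^{-1}g^mx\in R[U^\ab]$, where $m\geq1$ is minimal with $x^{-1}g^mx\in U$. Then $\Det(A)_U=\prod_x(1-w_U(x))$.

Let $Y=\langle g\rangle\backslash P/V$. By the usual formula for the transfer, $v_{U,V}w_U(x)$ is the product of the $w_V(y)$ over the $U$-orbit in $Y$ lying above $x$. All orbits have odd size, so
$$v_{U,V}\Det(A)_U=\sum_{J\subset Y,\ JU=J}(-1)^{|J|}\prod_{y\in J}w_V(y).$$
This is an $R$-linear combination of the mark vectors of the $W/V$-orbits of subsets $J$.

In general we may assume, by continuity, that the entries of $1-A$ are finite sums of such terms $ag$. Adjoin a variable $z$ with $\sigma(z)=z^p$. Expanding $\log\det=\mathrm{tr}\log$ shows that $\Det(1-z(1-A))$ is a $z$-adically convergent product of factors $\Det(1-z^nag)$, one for each primitive closed path in the matrix (Amitsur's formula~\cite{amitsur}). Hence every coefficient of the polynomial $(v_{U,V}\Det(1-z(1-A))_U)_U$ lies in $R\otimes\BB_{W,V}$. Now put $z=1$.
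\end{proof}

\begin{prop}\label{criterion}
Take $R=\OO$. If $f\in\cA(P)$ and $(f_U)$ satisfies \MW, then $f\in\cD(P)$.
\end{prop}
\begin{proof}
Let $g\neq1$, let $C=\langle g\rangle$, and let $W$ be the centralizer of $g$. Write $1_g$ for the indicator function of $g$ on $C$, and $c(g)$ for the coefficient of $g$ in $\log f_C$. Let $1_{[g]}$ be the indicator function of the class of $g$ in $P$. Counting conjugates gives
$$\Ind_C^P1_g=[W:C]\,1_{[g]},\qquad(\Ind_C^P1_g)^{(p)}=p\sum_{h^p=g}\Ind_{\langle h\rangle}^P1_h.$$
Therefore
\begin{equation}\label{tg}
[W:C]\,t(1_{[g]})=c(g)-\sum_{h^p=g}\sigma c(h).
\end{equation}

Now $\OO\otimes\BB_{W,C}=\mathcal B[C]$, where $\mathcal B$ is the Burnside ring of $W/C$ over $\OO$. For any $y\in\mathcal B[C]$, the coefficient of $g$ in $y^n/n$ lies in $\mathcal B$. To see this, lift $y$ to a polynomial $\tilde y(Z)$. For $p\nmid i$, the coefficient of $Z^i$ in $\tilde y^n/n$ is $i^{-1}$ times a coefficient of $\tilde y^{n-1}\tilde y'$.

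Apply this to $y=1-b^{|\FF^\times|}$, where $b=(v_{U,C}f_U)_U$. It follows that the coefficients $\beta_U$ of $g$ in $v_{U,C}\log f_U$ form an element of $\mathcal B$. Thus
$$\sum_U\mu(U/C)\beta_U\equiv0\bmod[W:C].$$
The transfer $U\to C$ is $u\mapsto u^{[U:C]}$. It lands in $C^p$ if $U/C$ is elementary abelian of rank at least $2$. So the last sum is the right side of (\ref{tg}), and $t(1_{[g]})\in\OO$. Also $t(1)\in\OO$ by (\ref{ablog}).

By Lemmas~\ref{torsion} and~\ref{wall} we may now assume $f_U=x_U$ and $x_P=1$. If $[W:V]=p$, then \MW\ says that $x_V-\Ver(x_W)$ is a trace. In a trace, every invariant group element has coefficient divisible by $p$. Hence $x_V=\Ver(x_W)$, and $f=1$.
\end{proof}

\section{Stark units and abelian extensions}
\label{sec:abelian}
\subsection{The leading term conjecture}
\label{sec:defect}
Fix an isomorphism $\CC\cong\CC_p$. Let $E/K$ be a Galois extension of number fields with group $G$. Let $S$ be a finite set containing the infinite and the ramified places. Let $T$ be a finite set, disjoint from $S$, containing two primes of different residue characteristic.

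The $T$-modified Tate complex of $E$ (\S2 of~\cite{bks}), tensored with $\ZZ_p$, is represented by a square matrix $A$ over $\ZZ_p[G]$, placed in degrees $0$ and $1$. Its kernel is $\ZZ_p\otimes O_{E,S,T}^\times$. Its cokernel is an extension of $\ZZ_p\otimes X_{E,S}$ by the $p$-part of the $(S,T)$-class group, where $X_{E,S}$ is the group of degree zero divisors above $S$. The regulator $\lambda$ identifies kernel and cokernel over $\CC_p$. After choosing splittings we obtain an automorphism $A+\lambda$, and we put
$$f(\rho)=L_{S,T}^*(0,\check\rho)\big/\Det(A+\lambda)(\rho).$$
The conjecture $\LTC_p(E/K)$ asserts that $f\in\Det(\ZZ_p[G]^\times)$ for every choice of $\CC\cong\CC_p$.

The class of $f$ modulo $\Det(\ZZ_p[G]^\times)$ is independent of $S$, $T$ and $A$. It is compatible with inflation and induction, and it is trivial for $E=K$ by the class number formula (see~\cite{burns}). By compactness we may fix one homomorphism $f$ on $R(G_k)$ which represents all these classes.

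From now on $K$ denotes a finite extension of $k$, and $f(\rho)=f(\Ind_{G_K}^{G_k}\rho)$ for $\rho\in R(G_K)$. Let $G_K(p)$ be the maximal pro-$p$ quotient of $G_K$. For a character $\chi$ of $G_K$ of order prime to $p$, we take $\OO=\ZZ_p[\chi]$ and define $f^\chi$ on $R(G_K(p))$ by $f^\chi(\rho)=f(\chi\rho)$. We write $D_v$ for a decomposition group, $K_\psi$ for the field cut out by a character $\psi$, and $\Gamma=\Gal(K_\infty/K)=\varprojlim\Gamma_n$ for the group of the cyclotomic $\ZZ_p$-extension.

\subsection{Integrality}
In this subsection we assume \RS.

\begin{lemma}\label{euler}
Let $E/K$ be abelian with group $G$, and define $f_G\in\CC_p[G]$ by $\psi(f_G)=f(\psi)$. Choose $g_v\in D_v$ for each place $v$, finite or infinite, which ramifies in $E$. Then
$$f_G\prod_v(g_v-1)\in\ZZ_p[G].$$
\end{lemma}
\begin{proof}
Let $S$ consist of the infinite places, the ramified places, and enough completely split primes to kill the $(S,T)$-class group. Include at least one split prime $v_0$, and let $s$ be the number of the other split places in $S$. Then
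$$\mathrm{coker}\,A\cong\ZZ_p[G]^s\oplus Y,\qquad Y=\bigoplus_{v\text{ ramified}}\ZZ_p[G/G_v].$$
So we may write $A=(B,0)$, where $B:\ZZ_p[G]^d\to\ZZ_p[G]^{d-s}$ has cokernel $Y$.

Let $\varepsilon$ be the Stark element attached to these $s$ places. Up to a unit of $\ZZ_p[G]$, we have for all $\Phi=(\Phi_i):\ZZ_p[G]^d\to\ZZ_p[G]^s$
\begin{equation}\label{stark}
(\Phi_1\wedge\dots\wedge\Phi_s)(\varepsilon)=f_G\det(B,\Phi).
\end{equation}
Indeed, both sides vanish at the characters occurring in $Y$. At any other character, both equal the leading term times $\det(\Phi\circ\lambda^{-1})$. By \RS\ the left side lies in $\ZZ_p[G]$. Taking coordinate projections for $\Phi$, we see that $f_G\,\mathrm{Fitt}(Y)\subset\ZZ_p[G]$.
\end{proof}

Take $E=K_\psi$ and $\psi(g_v)\neq1$. With Brauer induction this shows that $f$ is $\overline\QQ_p$-valued and commutes with $\Gal(\overline\QQ_p/\QQ_p)$.

\begin{thm}\label{abelian}
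$f^\chi\in\cA(G_K(p))$ for all $K$ and $\chi$.
\end{thm}
\begin{proof}
For a linear character $\psi$ of $G_K$, define $f_\psi=(f_{\psi,n})_n\in\varprojlim\QQ_p(\psi)[\Gamma_n]$ by $\eta(f_\psi)=f(\psi\eta)$. Let $\Sigma$ be the set of finite primes which divide $p$ or ramify in $K_\psi$. Put $J_v=\ker(D_v\to\Gamma)$. Call $v\in\Sigma$ \emph{exceptional} if $\psi(J_v)=1$. Such a prime divides $p$.

\emph{Step 1: if $\psi$ has no exceptional prime, then $f_\psi\in\ZZ_p[\psi][[\Gamma]]^\times$.} Apply Lemma~\ref{euler} to the layers of $K_\psi K_\infty/K$. The infinite places contribute only units. Choosing $g_v\in J_v$ with $\psi(g_v)\neq1$, we see that $p^{|\Sigma|}f_\psi$ is integral. Choosing $g_v\notin J_v$, we see that $f_\psi$ becomes integral on multiplication by a power series with $\mu$-invariant zero. Hence $f_\psi$ is integral.

The same holds for all conjugates of $\psi$ over $\QQ$. Their sum is a virtual permutation character, so $f$ takes a unit value on it. Thus $f(\psi)$ is a unit, and so is $f_\psi$.

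\emph{Step 2: $p^{|\Sigma|}f_\psi$ is integral for every $\psi$.} For $v\in\Sigma$ let $z_v:D_v\to\ZZ_p$ be surjective with kernel $J_v$. If $v$ is not exceptional, put $w_v=z_v$. If $v$ is exceptional, consider the compositum of the cyclotomic and the unramified $\ZZ_p$-extensions of $K_v$. Choose $w_v$, non-zero on inertia, so that $(z_v,w_v)$ identifies its Galois group with $\ZZ_p^2$. On inertia, $z_v$ is then a $\QQ_p$-multiple of $w_v$.

Fix $n$. By the Grunwald--Wang theorem, for any $m$ there is a character $\xi$ of $G_K$ of order $p^m$ which restricts to $w_v\bmod p^m$ for all $v\in\Sigma$. Each $v\in\Sigma$ has a single prime of $K_\xi$ above it. For large $m$, the restrictions to $G_{K_\xi}$ of $\psi$ and of $G_K\to\Gamma_n$ are unramified above the exceptional primes. For the other $v\in\Sigma$ we have $J_v\subset G_{K_\xi}$. So Lemma~\ref{euler} over $K_\xi$ shows that
$$p^{|\Sigma|}\prod_{i\bmod p^m}f_{\psi\xi^i,n}$$
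is integral. For $i\neq0$ the character $\psi\xi^i$ has no exceptional prime, so its factor is a unit by Step 1.

\emph{Step 3.} Let $M/K$ be a finite abelian $p$-extension, and write $\Gal(MK_\infty/K)=P_0\times\Gamma$. By Step 2, the distribution which $f^\chi$ defines on this group has bounded denominators. By Lemma~\ref{euler} with $g_v\notin J_v$, it becomes integral on multiplication by an element which is not a zero divisor modulo $p$. So it lies in the local ring $\OO[[P_0\times\Gamma]]$. Its augmentation $f(\chi)$ is a unit, as in Step 1. Since $K$ and $M$ are arbitrary, the theorem follows.
\end{proof}

\section{Totally odd characters}
\label{sec:odd}
In this section $K$ is totally real and $\chi$ is totally odd of order prime to $p$.

\begin{thm}\label{odd}
If $f^\chi\in\cA(G_K(p))$, then $f^\chi\in\cD(G_K(p))$.
\end{thm}

The hypothesis follows from \RS\ by Theorem~\ref{abelian}. It is in fact known unconditionally~\cite{bbds,dks}. We shall write $f^\chi$ as a quotient of two tuples satisfying \MW. Lemma~\ref{ring} lets us divide only when a $\mu$-invariant vanishes, and we arrange this by adding a tamely ramified variable.

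\subsection{Choosing the auxiliary primes}
Let $\kappa=\omega\langle\kappa\rangle$ be the cyclotomic character. Let $S$ contain the places above $p\infty$ and those ramified in $K_\chi$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Write $R\Gamma_T(G_S,-)$ for the mapping fibre of the restriction from $R\Gamma(G_S,-)$ to the cohomology of the residue fields at $T$.

Put $\Omega=\FF[[X]]$ and $\Omega_m=\Omega/X^m$. Fix a generator $\gamma$ of $\Gamma$, and write the image of $g\in G_K$ as $\gamma^{n(g)}$. Define
$$\Psi_0=\omega\chi^{-1}(1+X)^{-n}:G_K\lra\Omega^\times.$$
Given $a\geq1$ and a homomorphism $\alpha:G_K\to\ZZ/p^N$, put $\Psi_\alpha=\Psi_0\cdot(1+X^a)^{-\alpha}$. This character is defined modulo $X^{ap^N}$.

\begin{lemma}\label{aux}
There are integers $a\ge1$ and $c\ge0$ with the following property. For every $N\geq2$ there are a set $Q$ of $c$ primes outside $S\cup T$ and a homomorphism $\alpha:G_K\to\ZZ/p^N$, unramified outside $Q$, such that $X^{a-1}$ kills the image of
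$$H^1_T(G_{S\cup Q},\Omega_{2a}(\Psi_\alpha))\lra H^1_T(G_{S\cup Q},\Omega_a(\Psi_0)).$$
\end{lemma}
\begin{proof}
Let $\TT=\Omega(\Psi_0)$ and $\TT^*=\Omega(\omega\Psi_0^{-1})$, and let $c$ be the rank of $H^1(G_S,\TT)$. As $\Psi_0$ is totally even, $H^2(G_S,\TT)$ also has rank $c$. The local groups $H^2(K_v,\TT)$ are finite, because no prime splits completely in $K_\infty$. By Poitou--Tate duality there are independent classes $\xi_1,\dots,\xi_c\in H^1(G_S,\TT^*)$ which are locally trivial on $S$. Choose also independent classes $u_1,\dots,u_c\in H^1(G_S,\TT)$.

Let $\mathcal E$ be the group of $S'$-units of $K$, for a finite set $S'$ with trivial $S'$-class group. Put $K'=K_\chi(\mu_{p^\infty})$ and $K''=K'(\mathcal E^{1/p^\infty})$. The $u_i$ restrict to independent homomorphisms on $G_{K''}$. Indeed, if a linear combination vanishes there, then its image on $G_{K'}$ is finite and Galois stable, hence zero. The class is then inflated from an abelian group, so it is $\Omega$-torsion. The same holds for the $\xi_i$.

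Thus each of $\det(u_i(g_j))$ and $\det(\xi_i(g_j))$ is non-zero for some $(g_j)\in G_{K''}^c$. Both are additive in each $g_j$, and no group is a union of two proper subgroups. Changing one coordinate at a time, we find a single $(g_j)$ for which both are non-zero.

Choose $b$ so that $X^b$ is divisible by these two determinants and by $\Psi_0(\mathrm{Frob}_v)-1$ for $v\in T$. Require also that $X^b$ kills $H^1(G_S,\TT)/\sum\Omega u_i$ and the torsion of $H^2(G_S,\TT)$. Put $a=5b+1$.

Given $N$, choose distinct primes $q_j\notin S\cup S'\cup T$ whose Frobenius elements $\phi_j$ are so close to $g_j$ that:
\begin{itemize}
\item $q_j$ splits completely in $K(\mu_{p^N},\mathcal E^{1/p^N})$;
\item $\Psi_0(\phi_j)\equiv1\bmod X^{2a}$;
\item $u_i(\phi_j)\equiv u_i(g_j)$ and $\xi_i(\phi_j)\equiv\xi_i(g_j)\bmod X^a$.
\end{itemize}
By class field theory there is $\alpha_j:G_K\to\ZZ/p^N$ which is surjective on the inertia group at $q_j$ and unramified elsewhere. Put $Q=\{q_j\}$ and $\alpha=\sum\alpha_j$. Let $\tau_j$ generate tame inertia at $q_j$.

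Let $x$ be a cocycle of $G_{S\cup Q}$ in $\Omega_{2a}(\Psi_\alpha)$, with reduction $\bar x$ modulo $X^a$. On $D_{q_j}$, the pair $(x,\Psi_\alpha)$ is a homomorphism to a group of exponent dividing $p^2$. As $\mathbf Nq_j\equiv1\bmod p^2$, the images of $\phi_j$ and $\tau_j$ commute. This gives
$$\alpha(\phi_j)\bar x(\tau_j)=\alpha(\tau_j)\bar x(\phi_j),$$
where $\alpha(\tau_j)$ is a unit. The reciprocity law for $\bar x\cup\xi_i$ gives $\sum_j\epsilon_j\bar x(\tau_j)\xi_i(\phi_j)=0$, with $\epsilon_j\in\FF_p^\times$.

Hence $X^b\bar x$ vanishes at all $\tau_j$ and $\phi_j$. In particular it comes from $H^1(G_S,\TT/X^a)$, so $X^{3b}\bar x=\sum c_iu_i$ with $c_i\in\Omega_a$. Evaluating at the $\phi_j$ gives $X^bc_i=0$. Thus the class $X^{4b}\bar x$ is zero. Finally, $X^b$ kills the kernel of $H^1_T\to H^1$ for $\Omega_a(\Psi_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{odd}}
Let $\Pi$ be the Galois group over $K$ of the compositum of $K_\infty$ with a finite Galois $p$-extension. Let $\mathrm{Tw}$ be the automorphism $g\mapsto\langle\kappa\rangle(g)g$ of $\OO[[\Pi]]$ and of each $\OO[[U^\ab]]$.

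There is $f'\in\cA(\Pi)$ with $f'_U=\mathrm{Tw}(f^\chi_U)$. Indeed, a relation $\sum n_i\Ind_{U_i}^\Pi\psi_i=0$ gives $\prod(\psi_i\eta)(f^\chi_{U_i})^{n_i}=1$ for all characters $\eta$ of $\Gamma$ of finite order, hence also for $\eta=\langle\kappa\rangle$. If $f'=\Det(u)$, then $f^\chi=\Det(\mathrm{Tw}^{-1}u)$. By Proposition~\ref{criterion} it therefore suffices to show that $f'$ satisfies \MW\ on each finite quotient $P=\Gal(M/K)$ of $\Pi$.

Enlarge $S$ to contain the primes ramified in $M$, and take $a,c,Q,\alpha$ from Lemma~\ref{aux}. Put $R_N=\OO[[\Gamma\times\ZZ/p^N]]$. We view it as the ring $R$ of \S\ref{sec:mw}, with $H_0=\ZZ/p^N$ and $H_1$ generated by $\langle\kappa\rangle(\gamma)^{-1}\gamma$. Let $[g]$ be the image of $g\in G_K$ in $\Gamma\times\ZZ/p^N\times P$, and put
$$\pi(g)=\kappa(g)\chi(g)^{-1}[g]^{-1}\in R_N[P].$$
For $U\le P$ this induces a totally even character $\pi_U:G_{M^U}\to R_N[U^\ab]^\times$. By the choice of $H_1$,
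\begin{equation}\label{ver}
\pi_V\circ\Ver=v_{U,V}\circ\pi_U.
\end{equation}

\emph{The analytic side.} Let $\zeta_U$ be the Deligne--Ribet pseudomeasure~\cite{dr} of $M^U$ for the set $S\cup Q$. Its value at an even character $\kappa\psi$, with $\psi$ of finite order, is $L_{S\cup Q}(0,\psi)$. Put $\theta_U=\pi_U(\zeta_U)\in R_N'[U^\ab]$.

The theorem of Ritter and Weiss~\cite{rw} states the following. For $V\trianglelefteq W$ there is $g\in G_{M^W}$, whose transfers $g_U$ have non-trivial image in $\Gamma$, such that
$$\sum_{V\le U\le W}\mu(U/V)\Ver\big(2^{-[M^U:\QQ]}(1-g_U)\zeta_U\big)$$
is a $W/V$-trace in the Iwasawa algebra of the maximal totally real abelian extension of $M^V$ unramified outside $S\cup Q$.

Apply $\pi_V$, use (\ref{ver}), and divide by the invariant unit $1-\pi_V(g_V)$ of $R_N'[V^\ab]$. We obtain (\ref{mobius}) for the tuple $\Det(2^{-[K:\QQ]})\theta$. By Lemmas~\ref{ring} and~\ref{wall},
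$$e_N=\theta\cdot\prod_{v\in T}\Det(1-\pi(\mathrm{Frob}_v))$$
satisfies \MW. This tuple interpolates the values $L_{S\cup Q,T}(0,\chi^{-1}\check\rho)$.

\emph{The algebraic side.} The totally odd part of the complex of \S\ref{sec:defect} is that of $R\Gamma_T(\ZZ_p(1))[1]$ (see~\cite{bf,bks}). Let $A_N$ be a square matrix over $R_N[P]$ representing $R\Gamma_T(G_{S\cup Q},R_N[P](\pi))$ in degrees $1$ and $2$. Let $x_N$ be the tuple of images of the measures $f^\chi_{G_{M^U}}$ under $g\mapsto[g]$. By the definition of $f$,
\begin{equation}\label{main}
e_N=x_N\Det(A_N)
\end{equation}
holds at every finite level, up to the determinant of a unit. By compactness we may rescale $A_N$ so that it holds exactly. In particular $e_N$ has coefficients in $R_N$.

Map $R_N[P]$ to $\Omega_{ap^N}$ by sending $P$ to $1$, $\gamma$ to $1+X$, and the generator of $\ZZ/p^N$ to $1+X^a$. Then $\pi$ becomes $\Psi_\alpha$. The kernel of $A_N$ modulo $X^m$ is $H^1_T(G_{S\cup Q},\Omega_m(\Psi_\alpha))$. By Lemma~\ref{aux}, no elementary divisor of the image of $A_N$ is divisible by $X^{2a}$. The number of those which are not units is at most
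$$d_0=\dim_\FF H^1(G_S,\Omega_1(\Psi_0))+c+|T|.$$
So for large $N$ the determinant of the image has valuation at most $2ad_0$. This bound does not depend on $N$.

\emph{Passing to the limit.} Let $R=\OO[[H_1\times\ZZ_p]]=\varprojlim R_N$. Lift $e_N$, $x_N$ and $\Det(A_N)$ to tuples over $R$. Pass to a subsequence along which the lifts converge, say to $e$, $x$ and $d$. Then $e=xd$ by (\ref{main}). Both $e$ and $d$ satisfy \MW, by Lemma~\ref{ring}(ii) and because $R\otimes\BB_{W,V}$ is closed.

The image of $d_P$ in $R/p$ is non-zero, by the bound just proved. The image of $d_U$ is its $[P:U]$-th power, since all composition factors of $\FF[P/U]$ are trivial. So every $d_U$ is a unit over $R'$, and $x$ satisfies \MW\ by Lemma~\ref{ring}(i). The augmentation $R\to\OO$ of $H_1\times\ZZ_p$ commutes with $\sigma$ and sends $x$ to $(f'_U)_{U\le P}$. Lemma~\ref{ring}(ii) now completes the proof.\qed

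\section{From odd to even characters}
\label{sec:even}
Let $M/K$ be a finite Galois $p$-extension with group $P$, and let $\chi$ be a character of $G_K$ of order prime to $p$. Fix $\tilde P\to P$ as in Corollary~\ref{cover}. Fix also a quadratic character $\eta$ of $G_K$ such that
\begin{equation}\label{eta}
\eta(D_v)=1\text{ for every prime $v$ which ramifies in }M.
\end{equation}
Call a closed subgroup $H\subset G_K$ \emph{liftable} if $H\to P$ lifts to a continuous homomorphism $H\to\tilde P$. Call a profinite group \emph{$p$-hyperelementary} if it has the form $C\rtimes H_p$, with $C$ procyclic of order prime to $p$ and $H_p$ pro-$p$.

\begin{lemma}\label{lift}
A closed $p$-hyperelementary subgroup $H\subset G_K$ with $\eta(H)\neq1$ is liftable.
\end{lemma}
\begin{proof}
The map $H\to P$ factors through $H/C\cong H_p$. If $H^2(H_p,\FF_p)=0$, then $H_p$ is free and we are done.

Otherwise the fixed field of $H_p$, which contains $\mu_p$, has a Brauer class of order $p$. The Hasse principle for Brauer groups extends to infinite algebraic extensions by compactness. So there is a place $w$ of $\overline K$ with $H^2(H_p\cap D_w,\FF_p)\neq0$, and $w$ is finite since $p$ is odd. The group $D_w$ has strict cohomological dimension $2$, so its closed abelian pro-$p$ subgroups are trivial or isomorphic to $\ZZ_p$. Hence $H_p\cap D_w$ contains a commutator $b\neq1$. As $\mathrm{Aut}(C)$ is abelian, $b$ centralizes $C$.

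Decomposition groups of distinct places of $\overline K$ meet trivially (12.1.3 of~\cite{nsw}). For $s\in C$ we have $b\in D_w\cap D_{sw}$, so $C\subset D_w$. Next, $\eta(C)\neq1$ because $p$ is odd. For $h\in H$ we thus have $1\neq C\subset D_w\cap D_{hw}$, so $H\subset D_w$. By (\ref{eta}), $w$ is unramified in $M$. Then $D_w\to P$ factors through $\hat\ZZ$, and therefore lifts.
\end{proof}

\begin{lemma}\label{level}
There is an open normal subgroup $N$ of $G_K$ with the following property: if $U\supset N$, $U/N$ is $p$-hyperelementary and $\eta(U)\neq1$, then $U$ is liftable.
\end{lemma}
\begin{proof}
Let $N$ run through the open normal subgroups contained in $G_M\cap\ker\eta$. The counterexamples $U$ at level $N$ form an inverse system of finite sets, under the maps $U\mapsto UN'$. Suppose none of these sets is empty. Then there is a closed $p$-hyperelementary $H$ with $\eta(H)\neq1$ such that no $HN$ is liftable. But Lemma~\ref{lift} gives a lift on $H$. It is trivial on some $H\cap N$, and so extends to $HN$.
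\end{proof}

\begin{prop}\label{transfer}
Assume \RS. Then the restriction of $f^\chi/f^{\chi\eta}$ to $R(P)$ lies in $\cD(P)$.
\end{prop}
\begin{proof}
Take $N$ from Lemma~\ref{level}. Solomon's induction theorem (Theorem 8.10 of~\cite{isaacs}) gives
$$m\cdot1=\sum_in_i\Ind_{U_i}^{G_K}1,$$
where $m$ and the $n_i$ are integers, $p\nmid m$, and each $U_i/N$ is $p$-hyperelementary. Hence for $\rho\in R(P)$
$$\left(\frac{f^\chi(\rho)}{f^{\chi\eta}(\rho)}\right)^m=\prod_i\left(\frac{f(\chi\rho|_{U_i})}{f(\chi\eta\rho|_{U_i})}\right)^{n_i}.$$
The factors with $\eta(U_i)=1$ are trivial. For the others there is a lift $\beta:U_i\to\tilde P$. By Theorem~\ref{abelian} and Mackey's formula, the function
$$\tilde\rho\longmapsto f(\chi|_{U_i}\cdot(\tilde\rho\circ\beta))$$
lies in $\cA(\tilde P)$. By Corollary~\ref{cover} its restriction to $R(P)$, which is the numerator, lies in $\cD(P)$. The same holds for the denominator. Now use (\ref{pgroup}) to remove $m$.
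\end{proof}

\begin{cor}\label{even}
Assume \RS. If $K$ is totally real and $\chi$ is totally even or totally odd, then $f^\chi\in\cD(P)$.
\end{cor}
\begin{proof}
For $\chi$ totally odd, combine Theorems~\ref{abelian} and~\ref{odd}. For $\chi$ totally even, weak approximation gives a totally odd $\eta$ satisfying (\ref{eta}). Apply Proposition~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \textup{(\textbf{A})}]
Put $G=\Gal(L/k)$. As $f$ is Galois equivariant, it defines a class in $K_0(\ZZ_p[G],\QQ_p)$. Such a class vanishes if it vanishes on all $p$-elementary subquotients (Proposition 9 of~\cite{grw}). Let $\Gal(E/K)=C\times P$ be one of these, with $C$ cyclic of order prime to $p$. Its group ring is a product of rings $\ZZ_p[\chi][P]$. So we must show that $f^\chi\in\cD(P)$ for every character $\chi$ of $C$.

If $K$ is totally real, this is Corollary~\ref{even}. If $K$ is CM, then $\Gal(E/K)\cong\Gal(E^+/K^+)$, and $\chi$ is the restriction of a totally even character $\chi^+$ of $G_{K^+}$. Then $f^\chi=f^{\chi^+}f^{\chi^+\epsilon}$, where $\epsilon$ cuts out $K/K^+$. Corollary~\ref{even} applies to both factors.
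\end{proof}

\section{Applications to Ideal Class Groups}
\label{sec:applications}

\begin{proof}[Proof of Theorem \textup{(\textbf{B})}]
Since $\chi\neq\omega$, we can choose $T$ with $\chi(\mathrm{Frob}_v)\neq\omega(\mathrm{Frob}_v)$ for all $v\in T$. Then $T$ does not change the $\chi$-parts of the units and the class group, and its Euler factors lie in $\cD(P)$. By the hypothesis on $S$, the divisors above the finite primes of $S$ have trivial $\chi$-part.

So the $\chi$-part of the matrix $A$ of \S\ref{sec:defect} has kernel $(O_L^\times)^\chi$ and cokernel $A_L^\chi\oplus\OO[P]^r$. Write it as $(B,0)$. This gives the exact sequence. As in (\ref{stark}),
$$L_S^*(0,\chi^{-1}\check\rho)\det\rho(\Phi\circ\lambda^{-1})=f^\chi(\rho)\det\rho(B,\Phi),$$
up to a factor in $\cD(P)$ which does not depend on $\Phi$. By Corollary~\ref{even}, $f^\chi\in\cD(P)$. A change of basis of $\OO[P]^{n+r}$ absorbs both factors.
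\end{proof}

Chinburg's class $\Omega(L/k,3)$ compares the Galois structures of the units and the class group. His conjecture equates it with the root number class $W_{L/k}$. Theorem (\textbf{A}) and Theorem 2.2.4 of~\cite{burns} give:

\begin{cor}
Assume \RS\ for all odd $p$, and let $L/k$ be as in Theorem \textup{(\textbf{A})}. Then $\Omega(L/k,3)$ and $W_{L/k}$ have the same image in $K_0(\ZZ[\frac12][\Gal(L/k)])$.
\end{cor}

Finally we explain the restriction on $L$. Multiplying $f$ by the function below affects neither abelian extensions nor those of Theorem (\textbf{A}), yet it changes the class of $f$ for some other extension.

\begin{prop}\label{sharp}
There is a homomorphism $f_0:R(G_\QQ)\to\mu_p$ such that:
\begin{itemize}
\item[(i)] $(f_0)_U$ is an element of $U^\ab$ for every open $U$;
\item[(ii)] $f_0$ is trivial on $R(\Gal(E/\QQ))$ for every Galois CM field $E$;
\item[(iii)] $f_0\notin\Det(\ZZ_p[G]^\times)$ for some finite quotient $G$ of $G_\QQ$.
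\end{itemize}
\end{prop}
\begin{proof}
Let $K$ be imaginary quadratic, and let $q\equiv1\bmod p$ be a prime which splits in $K$ as $v\bar v$. Choose a character $\nu$ of $G_K$ of order $p$ which is trivial on $D_v$ but not on $D_{\bar v}$. Then $K_\nu/\QQ$ is not Galois, so $K_\nu$ lies in no CM field.

A Sylow pro-$p$ subgroup of $D_v$ has generators $\phi,\tau$ with $\phi\tau\phi^{-1}=\tau^q$. Let $\Pi$ be a Sylow pro-$p$ subgroup of $G_\QQ$ containing them. Put $V=\Pi\cap\ker\nu$ and $y=\tau^{(q-1)/p}$, so that $y^p\in[V,V]$. For an irreducible character $\rho$ of $\Pi$, put $f_1(\rho)=\xi(\Ver y)$ if $\rho=\Ind_V^\Pi\xi$ with $\xi$ linear, and $f_1(\rho)=1$ otherwise. We claim that for linear $\psi$
$$f_1(\Ind_U^\Pi\psi)=\begin{cases}\psi(\Ver y)&\text{if }U=V,\\1&\text{if }U\neq V.\end{cases}$$
The case $U=\Pi$ is clear. If $U=V$ and the induced character is reducible, then $\psi(\Ver y)=\psi(y)^p=1$, as required. If $U\subsetneq V$, the linear constituents of $\Ind_U^V\psi$, if any, form a coset of a non-trivial group of characters. Their product is trivial on $\Ver y$.

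In the remaining case $U$ lies in the kernel of a character $\nu'$ of order $p$ which is non-trivial on $V$. Twisting by $\nu'$ preserves $f_1$ and $\Ind_U^\Pi\psi$, so only the constituents $\Ind_V^\Pi\xi$ fixed by this twist can contribute. For these the conjugates of $\xi$ are the $\xi\nu'^i$, and $\xi(\Ver y)=1$. This proves the claim.

Put $f_0(\rho)=f_1(\rho|_\Pi)$. Mackey's formula gives (i). If $f_0(\rho)\neq1$, then $\nu$ is trivial on the Sylow subgroup $\Pi\cap\ker\rho$ of $G_K\cap\ker\rho$, hence on this whole group. This gives (ii).

For (iii), Mackey's formula shows that $(f_0)_U$ is $1$ for $U=G_K$, and $\Ver y$ for $U=G_{K_\nu}$. Now $y$ acts non-trivially on $\mu_q$. The transfer is injective on $p$-parts, because $G_K$ has strict cohomological $p$-dimension $2$. So $\Ver y-1$ is not a trace, and \MW\ fails on some finite $p$-quotient of $G_K$. By Lemma~\ref{wall}, $f_0$ is not a determinant.
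\end{proof}

\end{document}
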